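\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\bH}{\mathbb H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Texp}{\operatorname{Texp}}

\title{The heat equation from deterministic forcing\\ without scale separation}
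\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider a lattice of pinned harmonic oscillators in which each site feels a magnetic field generated by its own copy of a chaotic dynamical system. The dynamics is deterministic and conserves energy. When the chaotic systems run infinitely fast, homogenization replaces the fields by white noise. The known derivation of the heat equation for this model takes advantage of such a limit, and needs the speed of the forcing to diverge with the macroscopic scale.

We show that no separation of time scales is needed. For every fixed speed and strength of the forcing, and in every dimension, the energy profile converges under diffusive scaling to a solution of the heat equation with a finite, positive definite diffusion matrix. The equilibrium fluctuations converge to the stochastic PDE of fluctuating hydrodynamics. The field can be any nonconstant H\"older observable of an expanding circle map, or of a mixing Axiom~A basic set containing a fixed point. The results apply also to lattice Schr\"odinger equations. As the forcing speeds up, the diffusion matrix converges to that of the white noise model.

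The proofs combine smooth ergodic theory with scattering theory.
\end{abstract}

\section{Introduction}\label{sec-intro}

Let $q_x(t)$, $x\in\Z^d$, be the positions of a lattice of planar oscillators. Identifying the plane with $\C$, suppose that they obey Newton's equations
\begin{equation}\label{eq-chain}
\ddot q_x=(\Delta q)_x-\nu^2q_x-i\,a_x(t)\,\dot q_x ,
\end{equation}
where $\Delta$ is the lattice Laplacian, $\nu>0$, and $a_x(t)\in\R$ is a magnetic field. The field does no work, so energy is conserved. In its absence, energy travels ballistically.

We consider fields produced by deterministic chaos. Let $f:\Lambda\to\Lambda$ be a mixing hyperbolic basic set for a $C^2$ diffeomorphism, or a $C^2$ expanding circle map, and let $\mu$ be the equilibrium measure of a H\"older potential. This includes SRB and absolutely continuous invariant measures. Let $v:\Lambda\times[0,1)\to\R$ be bounded, measurable, and H\"older in the first variable uniformly in the second. Each $y\in\Lambda$ determines a signal $v^y(t)=v(f^{[t]}y,t-[t])$. Given $\eps>0$, set
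\begin{equation}\label{eq-force}
a_x(t)=\eps^{-1}v^{y_x}(\eps^{-2}t).
\end{equation}
The initial conditions $y_x$ are independent with law $\mu$. There is no noise in the evolution.

If $v$ has mean zero and $\eps$ is small, then $\int_0^ta_x$ is an approximation to Brownian motion of the kind studied by Kelly and Melbourne~\cite{KM16,KM17}. By their results, a finite piece of the lattice converges as $\eps\to0$, on bounded time intervals, to a stochastic differential equation (SDE). Oscillator lattices with energy-conserving noise are in turn known to satisfy the heat equation and to have Gaussian fluctuations~\cite{Bernardin,FNO}.

One of the main reasons for deriving stochastic models from deterministic ones is to transfer macroscopic laws of this kind to deterministic mechanics; see~\cite{Liverani}. However, these laws concern $N^d$ sites over a time $N^2$ as $N\to\infty$, which is out of reach of a limit theorem for fixed size and time. Canestrari, Liverani and Olla~\cite{CLO} obtained the heat equation for the mean energy of~\eqref{eq-chain} on a ring of $N$ oscillators forced by expanding maps, by letting $\eps\to0$ as a power of $N$. The microscopic dynamics then depends on the macroscopic scale and becomes stochastic in the limit. In this paper, we derive the heat equation and its fluctuations with $\eps$ \emph{fixed and arbitrary}.

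\medskip\noindent\emph{The class of equations.}
We work with the equation
\begin{equation}\label{eq-main}
i\dot\psi_x=(H\psi)_x+a_x(t)\,ee^*\psi_x,\qquad \psi_x\in\C^m,\quad x\in\Z^d .
\end{equation}
Here $e\in\C^m$ is a unit vector, and $H$ is a self-adjoint convolution operator on $\ell^2(\Z^d,\C^m)$ with exponentially decaying kernel and symbol $H(p)$, $p\in\T^d=(\R/2\pi\Z)^d$. The conserved energy is $\sum_x|\psi_x|^2$. Our assumption on the forcing is:
\begin{itemize}
\item[(V)] There is a periodic point $\bar y$ such that $v^{\bar y}$ is a constant $\bar v$, and there is a point $y$ such that $v^y$ is not almost everywhere equal to $\bar v$.
\end{itemize}
If $f$ has a fixed point and $v(y,s)=v(y)$, then (V) says only that $v$ is nonconstant. Put $\bar a=\eps^{-1}\bar v$ and $\bar H(p)=H(p)+\bar a\,ee^*$. We require two nondegeneracy conditions.
\begin{itemize}
\item[(H1)] The vector $e$ is cyclic for $\bar H(p)$ for every $p$. In particular, the eigenvalues $E_1(p)<\dots<E_m(p)$ of $\bar H(p)$ are simple and real-analytic.
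\item[(H2)] The function $E_i(\cdot+k)-E_j$ is constant only if $i=j$ and $k=0$.
\end{itemize}

\noindent\emph{Two special cases.}
The Schr\"odinger equation $i\dot\psi=-\Delta\psi+a\psi$ has $m=1$ and clearly satisfies (H1) and (H2).

For the oscillators~\eqref{eq-chain}, let $Q=(\nu^2-\Delta)^{1/2}$ and $\psi=(Qq,\dot q)$. Then~\eqref{eq-main} holds with
\[
H=\begin{pmatrix}0&iQ\\-iQ&0\end{pmatrix},\qquad e=\begin{pmatrix}0\\1\end{pmatrix}.
\]
Condition (H1) holds since $Q(p)>0$. The eigenvalues are $\bar a/2\pm s(p)$ where $s^2=Q^2+\bar a^2/4$. If $s(\cdot+k)-s$ is constant, then the constant is zero by integration, so $k=0$. If $s(\cdot+k)+s=c$, then $2cs=c^2+s^2-s(\cdot+k)^2$. This makes $s$ a trigonometric polynomial whose square has degree one in $p_1$, which is impossible. Hence (H2) holds. In both cases there is no restriction on $\eps$ or $\bar v$.

\medskip
We now state the results. Expectation over the initial conditions is denoted by $\E$. Given a positive definite matrix $D$ and a function $\varphi$ on $\R^d$, let $\varphi_t$ be the solution of the heat equation $\partial_t\varphi_t=\nabla\cdot D\nabla\varphi_t$ with $\varphi_0=\varphi$.

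\begin{thm}[Heat equation]\label{thm-heat}
Fix $\eps>0$ and assume (V), (H1), (H2). There is a real symmetric positive definite matrix $D=D_\eps$ such that the following hold as $N\to\infty$, for every $t>0$ and $\varphi\in C_c(\R^d)$.
\begin{itemize}
\item[(a)] Uniformly over deterministic initial conditions with $\sum_x|\psi_x(0)|^2\le1$,
\[
\E\sum_x\varphi(x/N)|\psi_x(N^2t)|^2-\sum_x\varphi_t(x/N)|\psi_x(0)|^2\to0 .
\]
\item[(b)] Let $\psi(0)=\psi^N(0)$ be random, centered and independent of $(y_x)$. Suppose either that it is Gaussian with covariance operator bounded uniformly in $N$, or that the $\psi_x(0)$ are independent with uniformly bounded fourth moments. If the measures $N^{-d}\sum_x\E|\psi_x(0)|^2\delta_{x/N}$ converge vaguely to $u(z)\,dz$, then
\[
N^{-d}\sum_x\varphi(x/N)|\psi_x(N^2t)|^2\to\int\varphi\,u_t\,dz\qquad\text{in probability.}
\]
\end{itemize}
\end{thm}

In thermal equilibrium, the $\psi_x(0)$ are independent standard complex Gaussian vectors, independent of $(y_x)$. The energy fluctuation field is then
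\[
Y^N_t(\varphi)=N^{-d/2}\sum_x\varphi(x/N)\bigl(|\psi_x(N^2t)|^2-m\bigr).
\]

\begin{thm}[Convergence to SPDE]\label{thm-spde}
Under the same assumptions, the finite-dimensional distributions of $\{Y^N_t(\varphi):t\ge0,\ \varphi\in C_c(\R^d)\}$ converge to those of the stationary solution of
\[
\partial_tY=\nabla\cdot D\nabla Y+\nabla\cdot(\sqrt{2mD}\,\dot W),
\]
where $\dot W$ is $\R^d$-valued space-time white noise. That is, the limit is centered Gaussian with $\E\,Y_t(\varphi)Y_s(\varphi')=m\int\varphi_{|t-s|}\,\varphi'\,dz$.
\end{thm}

For the oscillators, $\frac12|\psi_x|^2$ can be replaced in these theorems by the usual local energy; see Remark~\ref{rmk-energy}.

Our third result says that the macroscopic limit commutes with homogenization. Suppose that $\tilde v=\int_0^1v(\cdot,s)\,ds$ has mean zero, and let $\Sigma=\lim_n n^{-1}\int(\sum_{j<n}\tilde v\circ f^j)^2\,d\mu$. The white noise model associated with~\eqref{eq-main} is the Stratonovich equation
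\begin{equation}\label{eq-sde}
i\,d\psi_x=(H\psi)_x\,dt+ee^*\psi_x\circ dW_x,
\end{equation}
where the $W_x$ are independent Brownian motions with variance $\Sigma$. Its diffusion matrix $D_0$ is defined in Section~\ref{sec-sde}.

\begin{thm}[Comparison with the SDE]\label{thm-sde}
Assume (V), and assume (H1), (H2) for all small $\eps$. If $\int\tilde v\,d\mu=0$ and $\Sigma>0$, then $D_\eps=D_0+O(\eps)$ as $\eps\to0$.
\end{thm}

\noindent\emph{Scope of the results.}
The forcing may be slow or strong, and may even be a coboundary, in which case the limiting Brownian motion in~\cite{KM16} vanishes. When $v$ is smooth on the suspension of $f$, the whole system is a smooth autonomous differential equation. As in~\cite{CLO}, equation~\eqref{eq-main} is linear in $\psi$, and $\psi$ does not act back on the chaotic variables. We use both facts in an essential way. We work on the infinite lattice, and (H1) excludes the unpinned case $\nu=0$.

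\medskip\noindent\emph{Structure of the proofs.}
The evolution of a quadratic observable is isometric. The observable loses norm only when it is conditioned on the past of the chaotic orbits, and we need a lower bound for this loss that is uniform in the volume. To get one, we look at space-time boxes in which all sites shadow the periodic orbit $\bar y$. Letting one site make a homoclinic excursion has the effect of a local scatterer. We show that such scatterers generate all local operators. Consequently, an observable that loses little norm is close to a slowly varying multiple of the energy density. This gives a spectral gap without any small parameter.

\medskip\noindent\emph{Structure of the paper.}
Section~\ref{sec-prelim} contains preliminary estimates. In Section~\ref{sec-cohom}, we remove the dependence of the forcing on the future. Section~\ref{sec-scat} proves a Poincar\'e inequality for scattering operators, and Section~\ref{sec-diss} converts it into a dissipation estimate. These two sections are the core of the paper. The spectral gap is obtained in Section~\ref{sec-gap}. Theorems~\ref{thm-heat} and~\ref{thm-spde} are proved in Section~\ref{sec-proofs}, and Theorem~\ref{thm-sde} in Section~\ref{sec-sde}.

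We end with some further related work. Kang and Schenker~\cite{KS}, building on Pillet~\cite{Pillet}, proved diffusion of the mean density for Schr\"odinger equations in a Markov random potential. We borrow their Fourier decomposition of the averaged dynamics. Their source of dissipation, a Markov generator with a spectral gap on $L^2$, is not available here. Homoclinic holonomies are a classical tool for compact group extensions of hyperbolic systems~\cite{Brin,Dolgopyat}. Diffusion in deterministic systems has also been obtained for the Lorentz gas~\cite{BS} and for dissipative coupled maps in a perturbative regime~\cite{BK}, and a mesoscopic stochastic equation for energy transport was derived in a weak coupling limit in~\cite{DL}.

\medskip\noindent\emph{Notation.}
We write $\|\cdot\|$ for the operator norm and $\|\cdot\|_2$ for the Hilbert--Schmidt norm on $\ell^2=\ell^2(\Z^d,\C^m)$. Functions on $\Z^d$ are identified with multiplication operators, and $X$ is the position operator. Translation by $x$ is $T_x$, and $\mathbf e_1,\dots,\mathbf e_d$ are the unit vectors of $\Z^d$. We set $e_x=\delta_x\otimes e$ and $J_x=-ie_xe_x^*$. The time-ordered exponential $\Texp\int B(t)\,dt$ is the propagator of $\dot S=B(t)S$ over the interval of integration. Constants $C,c>0$ may change from line to line.

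\section{Symbolic dynamics and quasi-local operators}\label{sec-prelim}

In this section, we fix normalizations and collect some estimates that are uniform in the volume.

\subsection{Coding}

By~\cite{Bowen70,Bowen75}, $(\Lambda,f,\mu)$ is a finite-to-one H\"older factor of a mixing subshift of finite type with a Gibbs measure. In particular, periodic points lift to periodic points. For an expanding map the subshift is one-sided, and we take its two-sided extension. So we may suppose that $\Lambda$ is a two-sided subshift and $(fy)_j=y_{j+1}$. Replacing $f$, $\eps$, $v^y(t)$ by $f^q$, $q^{1/2}\eps$, $q^{1/2}v^y(qt)$ changes neither $a_x$ nor $\Sigma$. Hence we may suppose that $\bar y$ is the constant sequence with symbol $0$.

Until Section~\ref{sec-sde}, $\eps$ is fixed. We measure time in units of $\eps^2$ and absorb $\bar a\,ee^*$ into $H$. Thus $a_x=v^{y_x}$, $v^{\bar y}=0$ and $\bar H=H$. There is $\theta_0\in(0,1)$ such that
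\begin{equation}\label{eq-holder}
|v^y(t)-v^{y'}(t)|\le C\theta_0^r\quad\text{if $y_j=y'_j$ for $|j-t|\le r$.}
\end{equation}

From now on, $y=(y_{x,j})$ denotes a point of $\Omega=\Lambda^{\Z^d}$, equipped with the product measure, and $f$ acts on all sites at once. We call $(y_{x,j})_{x\in\Z^d}$ the $j$th \emph{layer}. Let $\cF_I$ be the $\sigma$-algebra generated by the layers in $I$, and let $\cF_n=\cF_{(-\infty,n]}$. Write $\E_r=\E(\,\cdot\,|\cF_{(-r,0]})$.

\begin{prop}\label{prop-gibbs}
After increasing $\theta_0<1$, the following hold for all $r\ge1$ and all square integrable $G$ with values in a Hilbert space.
\begin{itemize}
\item[(a)] If $G$ is $\cF_{(r,\infty)}$-measurable, then $\|\E(G|\cF_0)-\E G\|_{L^2}\le C\theta_0^r\|G\|_{L^2}$.
\item[(b)] If $G$ is $\cF_{(-r,\infty)}$-measurable, then $\|\E(G|\cF_0)-\E_rG\|_{L^2}\le C\theta_0^r\|G\|_{L^2}$.
\item[(c)] Given the layers outside $\{1,\dots,r\}$, the words $(y_{x,1},\dots,y_{x,r})$ are independent for different $x$, and each compatible word has conditional probability at least $c_r>0$.
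\end{itemize}
\end{prop}

\begin{proof}
Consider one site. By~\cite[Chapter~1]{Bowen75}, $|\mu(A\cap B)-\mu(A)\mu(B)|\le C\theta_0^r\mu(A)\mu(B)$ for events $A$ and $B$ determined by the coordinates to the left and right of a gap of length $r$. Also, the logarithm of the conditional probability of a symbol given all earlier symbols is a H\"older function on admissible sequences. Multiplying these conditional probabilities gives (c). It also shows that the same inequality holds for $\mu$ conditioned on any word filling the gap.

In both cases, conditional expectation from the right of the gap to the left fixes the constants and has norm at most $\min\{1,C\theta_0^r\}$ on their orthogonal complement in $L^2$. A countable tensor product of such operators has the same property. (This is the tensorization of maximal correlation~\cite{Wits}.) Tensoring with the identity on a Hilbert space gives (a), and gives (b) after conditioning on $\cF_{(-r,0]}$.
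\end{proof}

\subsection{Quasi-local operators}

Let $\kappa>0$ be small and let $w_x=e^{\kappa|X-x|/2}$. For operators on $\ell^2$, define
\[
|V|_*=\sup_\beta\|e^\beta Ve^{-\beta}\|,\qquad |b|_x=\max\{\|w_xb\|,\|bw_x\|\},
\]
where $\beta:\Z^d\to\C$ ranges over $\kappa$-Lipschitz functions. We call $V$ \emph{quasi-local} if $|V|_*<\infty$. Both norms are submultiplicative and invariant under adjoints. Moreover, $|Vb|_x$ and $|bV|_x$ are at most $|V|_*|b|_x$, and the matrix entries of $V$ satisfy $\|V_{xx'}\|\le|V|_*e^{-\kappa|x-x'|}$.

If $B$ is block diagonal and supported at distance at least $R$ from $x$, then
\begin{equation}\label{eq-sep}
|V_1J_xV_2BV_3|_x\le e^{-\kappa R/2}\|B\|\,|V_1|_*|V_2|_*|V_3|_* .
\end{equation}
Indeed, $J_xV_2BV_3w_x=(J_xV_2w_x^2)(w_x^{-1}B)(w_x^{-1}V_3w_x)$, and the bound with $w_x$ on the left is similar. Taking adjoints gives the same estimate with $B$ to the left of $J_x$.

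Let $U^y(t,s)$ be the unitary propagator of~\eqref{eq-main}. Its generator is $-iH+\sum_xa_x(t)J_x$. The Schur test gives $\|e^\beta He^{-\beta}-H\|\le C_0\kappa$, and $e^\beta$ commutes with each $J_x$. Hence
\begin{equation}\label{eq-LR}
|U^y(t,s)|_*\le e^{C_0\kappa|t-s|}.
\end{equation}
We take $\kappa$ so small that $\theta_1=\theta_0e^{2C_0\kappa}<1$, and fix $\theta\in(\theta_1^{1/2},1)$. One more smallness condition on $\kappa$ appears in Lemma~\ref{lem-range}.

\subsection{Distance from slowly varying observables}

For a Hilbert--Schmidt operator $\rho$, let $r_\rho(x)=m^{-1}\tr\rho_{xx}$ and define
\begin{align*}
\cE(\rho)&=\|\rho-r_\rho\|_2^2+\sum_{x}\sum_{l=1}^d|r_\rho(x+\mathbf e_l)-r_\rho(x)|^2,\\
d_x(\rho)&=\|w_x^{-1}(\rho-r_\rho(x)I)\|_2+\|(\rho-r_\rho(x)I)w_x^{-1}\|_2 .
\end{align*}
Note that $\cE^{1/2}$ is a seminorm and $\cE(\rho)\le C\|\rho\|_2^2$. Let $\mathcal B$ be the finite set of matrix units supported on the sites $0,\mathbf e_1,\dots,\mathbf e_d$.

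\begin{prop}\label{prop-E}
\begin{itemize}
\item[(a)] $\|[b,\rho]\|_2\le|b|_x\,d_x(\rho)$, and $\sum_xd_x(\rho)^2\le C\cE(\rho)$.
\item[(b)] $\|[V,\rho]\|_2^2\le C|V|_*^2\,\cE(\rho)$.
\item[(c)] $\cE(\rho)\le C\sum_x\sum_{b\in\mathcal B}\|[T_xbT_x^*,\rho]\|_2^2$.
\end{itemize}
\end{prop}

\begin{proof}
Let $\rho'=\rho-r_\rho(x)I$. The first part of (a) holds since $[b,\rho]=[b,\rho']$. For the second, write $\rho'=(\rho-r_\rho)+(r_\rho-r_\rho(x))$ and use
\[
\sum_x|r_\rho(x+z)-r_\rho(x)|^2\le C|z|^2\cE(\rho).
\]
If $\pi_x$ is the projection onto the site $x$, then $\|[V,\rho']\pi_x\|_2\le2|V|_*d_x(\rho)$. Squaring and summing over $x$ gives (b). Finally, for standard basis vectors $u,u'$,
\[
\|[uu'^*,\rho]\|_2^2\ge|\rho_{uu}-\rho_{u'u'}|^2+\sum_{u''\ne u}|\rho_{u''u}|^2,
\]
which gives (c).
\end{proof}

Suppose that $V$ is a product of $n$ unitaries, each with $|\cdot|_*\le C$. By (b) and the Leibniz rule for commutators,
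\begin{equation}\label{eq-tele}
\|V^*\rho V-\rho\|_2^2\le Cn^2\cE(\rho),\qquad \cE(V^*\rho V)\le Cn^2\cE(\rho).
\end{equation}
It will be important that these bounds are polynomial in $n$.

\section{Cohomology for the propagator}\label{sec-cohom}

In this section, we replace the propagator by a cohomologous cocycle that depends only on the past. This is an operator version of Sinai's construction~\cite{Sinai}.

For each symbol, fix an admissible continuation to the right. Let $y^{[n]}$ be the configuration that agrees with $y$ in layers $j\le n$ and follows these continuations afterwards. Define
\[
\Theta(y)=\lim_{T\to\infty}U^{y^{[0]}}(0,-T)\,U^y(0,-T)^{-1},\qquad
V_n(y)=\Theta(f^ny)\,U^y(n,0)\,\Theta(y)^{-1}.
\]

\begin{lemma}\label{lem-cohom}
The limit exists in $|\cdot|_*$. The operators $\Theta(y)$ are unitary and $\sup_y|\Theta(y)|_*<\infty$. We have $V_{n+n'}=(V_n\circ f^{n'})V_{n'}$ and
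\begin{equation}\label{eq-Vn}
V_n(y)=\lim_{T\to\infty}U^{y^{[n]}}(n,-T)\,U^{y^{[0]}}(0,-T)^{-1},
\end{equation}
so $V_n$ is $\cF_n$-measurable. If $y$ and $y'$ agree in the layers $|j|\le r$, then
\[
|\Theta(y)-\Theta(y')|_*+|V_1(y)-V_1(y')|_*\le C\theta^r.
\]
\end{lemma}

\begin{proof}
At time $-T$, the forcings for $y$ and $y^{[0]}$ differ by $O(\theta_0^T)$ uniformly in $x$. By~\eqref{eq-LR}, the $T$-derivative of the expression defining $\Theta$ is $O(\theta_1^T)$ in $|\cdot|_*$. This gives existence and boundedness. The two identities follow by substitution.

For the last statement, stop the limit at $T=r/2$, with error $O(\theta_1^{r/2})$. On $[-r/2,1]$ the forcings for $y$ and $y'$ differ by $O(\theta_0^{r/2})$, and so do those for $y^{[0]}$ and $y'^{[0]}$. By Duhamel's formula, the stopped expressions differ by $O(r\theta_1^{r/2})$. The same bound holds for $U^y(1,0)-U^{y'}(1,0)$.
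\end{proof}

Let $\bH$ be the space of random Hilbert--Schmidt operators with $\|F\|_\bH^2=\E\|F\|_2^2<\infty$. Define
\[
\cK F=V_1^*(F\circ f)V_1,\qquad \cP F=\E(\cK F|\cF_0).
\]
Then $\cK$ is an isometry and $\cK^nF=V_n^*(F\circ f^n)V_n$. Since $V_1$ is $\cF_1$-measurable, $\cP^nF=\E(\cK^nF|\cF_0)$. In particular,
\begin{equation}\label{eq-pyth}
\|F\|_\bH^2-\|\cP^nF\|_\bH^2=\|\cK^nF-\E(\cK^nF|\cF_0)\|_\bH^2 .
\end{equation}

\section{A Poincar\'e inequality for scattering operators}\label{sec-scat}

In this section, we study a single homoclinic excursion from the periodic orbit. Sequences with finitely many nonzero symbols are dense in $\Lambda$. By (V) and~\eqref{eq-holder}, there is such a sequence $\eta$ for which $g=v^\eta$ is not almost everywhere zero. Note that $|g(t)|\le C\theta_0^{|t|}$. For $x\in\Z^d$ and $j\in\Z$, the scattering operator for this excursion at site $x$ and time $j$ is
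\[
h_{x,j}=\Texp\int_{\R}g(t-j)\,e^{itH}J_xe^{-itH}\,dt .
\]
It is unitary. Let $K_{x,j}=h_{x,j}-I$ and $K=K_{0,0}$. Then $K_{x,j}=T_xe^{ijH}Ke^{-ijH}T_x^*$, and $|K_{x,j}|_0<\infty$ by~\eqref{eq-LR}. In particular, $K_{x,j}$ is compact.

\begin{thm}\label{thm-poincare}
There are $j_0\ge0$ and $c>0$ such that, for every Hilbert--Schmidt operator $\rho$,
\[
\sum_x\sum_{|j|\le j_0}\|[h_{x,j},\rho]\|_2^2\ge c\,\cE(\rho).
\]
\end{thm}

Let $\cA$ be the $*$-algebra, without unit, generated by all the $K_{x,j}$. The theorem is a consequence of the next two lemmas.

\begin{lemma}\label{lem-irred}
The algebra $\cA$ acts irreducibly on $\ell^2$.
\end{lemma}

\begin{proof}
Diagonalizing $H$, identify $\ell^2$ with $L^2(\Gamma)$, where $\Gamma=\T^d\times\{1,\dots,m\}$. For $\gamma=(p,i)$, write $E(\gamma)=E_i(p)$. By (H1), the eigenvectors can be chosen so that $e_0$ corresponds to a continuous function $c(\gamma)>0$. By (H2), each $E_i$ is a nonconstant analytic function, so preimages of null sets under $E$ are null.

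\emph{Step 1. The kernel of $K$ is nonzero almost everywhere.}
Let $u_t=e^{itH}e_0$, so that $e^{itH}J_0e^{-itH}=-iu_tu_t^*$. The Dyson series gives $K=\iint u_tu_s^*\,dM(t,s)$ for a complex measure $M$ on $\R^2$. The first term of the series contributes $-ig(t)\,dt$ on the diagonal. The remaining terms contribute a density bounded by $C|g(t)g(s)|$. Thus $M\ne0$ and $M$ has exponential tails. Hence $\widehat M(E,E')=\iint e^{itE-isE'}\,dM$ is real-analytic on $\R^2$ and not identically zero. The kernel of $K$ is
\[
K(\gamma,\gamma')=c(\gamma)c(\gamma')\widehat M(E(\gamma),E(\gamma')),
\]
which is therefore nonzero almost everywhere.

\emph{Step 2. The von Neumann algebra $\cA''$ contains $L^\infty(\Gamma)$.}
This algebra is invariant under conjugation by $T_x$ and $e^{iH}$. Fix $(z,j)$ and let $b=K^*K_{z,j}$. The matrix entries of $b$ are absolutely summable, so $\sum_xT_xbT_x^*$ converges strongly to a convolution operator in $\cA''$. Now average this operator over conjugation by $e^{ilH}$, $1\le l\le L$, and let $L\to\infty$. By (H2), $E_i(p)-E_{i'}(p)\notin2\pi\Z$ almost everywhere when $i\ne i'$. So the averages converge strongly to multiplication by
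\begin{equation}\label{eq-mult}
b(\gamma,\gamma)=\int_\Gamma|K(\gamma',\gamma)|^2\,e^{i(z,j)\cdot(\iota(\gamma')-\iota(\gamma))}\,d\gamma',
\end{equation}
where $\iota:\Gamma\to\T^{d+1}$ is given by $\iota(p,i)=(-p,E_i(p))$. The map $\iota$ is injective off a null set.

As $(z,j)$ varies, the numbers~\eqref{eq-mult} are the Fourier coefficients of a measure $\sigma_\gamma$ on $\T^{d+1}$, which is nonzero for almost every $\gamma$. Suppose that $\sigma_{\gamma_1}=\sigma_{\gamma_2}\ne0$, and write $\iota(\gamma_2)-\iota(\gamma_1)=(-k,\alpha)$. Then $\iota(\gamma')+(-k,\alpha)\in\iota(\Gamma)$ for a set of $\gamma'$ of positive measure. So, for some $i,i'$, we have $E_i(p+k)-E_{i'}(p)\in\alpha+2\pi\Z$ on a set of positive measure. By analyticity this difference is constant. By (H2), $k=0$ and $i=i'$, so $\iota(\gamma_1)=\iota(\gamma_2)$. The countably many functions~\eqref{eq-mult} thus separate points off a null set, and so they generate $L^\infty(\Gamma)$.

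\emph{Step 3.}
Since $L^\infty(\Gamma)$ is maximal abelian, an operator commuting with $\cA$ is multiplication by a function $\phi$. Commutation with $K$ gives $(\phi(\gamma)-\phi(\gamma'))K(\gamma,\gamma')=0$ almost everywhere. By Step~1, $\phi$ is constant.
\end{proof}

\begin{lemma}\label{lem-range}
For $\kappa$ small, the ranges of the elements of $\cA$ span a dense subspace of $\ell^2_w=\{u:w_0u\in\ell^2\}$.
\end{lemma}

\begin{proof}
Let $\psi$ be an element of the dual space, so $w_0^{-1}\psi\in\ell^2$, that annihilates these ranges. Then $K_{x,0}\psi=0$ for all $x$. We show that $\psi=0$.

Take $x=0$. We have $K\psi=\int\phi(t)u_t\,dt$, where $\phi$ solves
\[
\phi(t)=-ig(t)\Bigl\langle u_t,\ \psi+\int_{-\infty}^t\phi(s)u_s\,ds\Bigr\rangle .
\]
Since $|\langle u_t,\psi\rangle|\le Ce^{C_0\kappa|t|}$, the function $\phi$ decays exponentially and its Fourier transform is analytic. As $K\psi=0$, this transform vanishes on the range of $E$, which contains an interval. Hence $\phi=0$, and therefore $g(t)\langle u_t,\psi\rangle=0$, almost everywhere. The function $t\mapsto\langle u_t,\psi\rangle$ is analytic, so it vanishes identically. Differentiating at $t=0$, and arguing in the same way at each site, we obtain
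\[
\langle H^le_x,\psi\rangle=0\quad\text{for all $l\ge0$, $x\in\Z^d$.}
\]

By (H1), the matrix with columns $e,H(p)e,\dots,H(p)^{m-1}e$ is invertible for each $p$. Its inverse is analytic in $p$, so it has exponentially decaying Fourier coefficients. If $\kappa$ is small, each standard basis vector of $\ell^2$ is therefore a linear combination of the $H^le_x$ that converges in $\ell^2_w$. Hence $\psi=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-poincare}]
An irreducible $*$-algebra of compact operators is norm dense in the compact operators~\cite[Section~I.10]{Davidson}. For $b_1,b_2\in\cA$ and bounded $B$, we have $|b_1Bb_2^*|_0\le|b_1|_0\|B\||b_2|_0$. By Lemma~\ref{lem-irred}, the closure of $\cA$ in $|\cdot|_0$ thus contains $(b_1u)(b_2u')^*$ for all $u,u'\in\ell^2$. Since $|uu'^*|_0\le\|w_0u\|\|w_0u'\|$, Lemma~\ref{lem-range} shows that this closure contains every finite matrix.

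Given $\delta>0$, choose for each $b\in\mathcal B$ an element $b'\in\cA$ with $|b-b'|_0\le\delta$. By Proposition~\ref{prop-E}(a,c),
\[
\cE(\rho)\le C\sum_x\sum_{b\in\mathcal B}\|[T_xb'T_x^*,\rho]\|_2^2+C\delta^2\cE(\rho).
\]
Fix $\delta$ so that the last term can be absorbed. Each $b'$ is a polynomial in finitely many of the $h_{z,j}$ and their adjoints. Now apply the Leibniz rule, noting that $\|[h^*,\rho]\|_2=\|[h,\rho]\|_2$ for unitary $h$.
\end{proof}

\section{Dissipation estimates}\label{sec-diss}

In this section, we bound the loss of norm~\eqref{eq-pyth} from below.

\begin{thm}\label{thm-diss}
There are $\ell\ge1$ and $C>0$ such that, for all $n>2\ell$ and all $\cF_0$-measurable $F\in\bH$,
\[
\E\,\cE(F)\le Cn^2\bigl\{\|F\|_\bH^2-\|\cP^nF\|_\bH^2+\|F-\E_{n-2\ell}F\|_\bH^2\bigr\}.
\]
\end{thm}

Let $n>2\ell$, and fix the layers outside $\{1,\dots,2\ell\}$. Write $\zeta_x$ for the word at site $x$ in these positions, and let $a^\zeta$ be the forcing generated by $y^{[n]}$. The subshift is mixing, so for some $n_0$ independent of $\ell$ there are compatible words $\bar\zeta_x$ having symbol $0$ in positions $n_0,\dots,2\ell-n_0$. Let $\bar U$ be the propagator for $a^{\bar\zeta}$, and define
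\[
S(\zeta)=\Texp\int_{-\infty}^n\bar U(\ell,t)\sum_x(a_x^\zeta-a_x^{\bar\zeta})(t)\,J_x\,\bar U(t,\ell)\,dt .
\]
Passing to the interaction picture in~\eqref{eq-Vn}, we find that
\begin{equation}\label{eq-factor}
V_n(y)=\bar U(n,\ell)\,S(\zeta)\,Z,
\end{equation}
where $Z=\lim_{T\to\infty}\bar U(\ell,-T)U^{y^{[0]}}(0,-T)^{-1}$ is unitary and does not depend on $\zeta$.

\begin{lemma}\label{lem-window}
There are $\ell$ and $c>0$, independent of $n$ and of the fixed layers, such that
\[
\Var(S^*\rho S)\ge c\,\cE(\rho)
\]
for every Hilbert--Schmidt $\rho$ that does not depend on $\zeta$. The variance is taken in $\|\cdot\|_2$ with respect to the conditional law of $\zeta$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm-diss}]
Suppose first that $F=\E_{n-2\ell}F$. Then $F\circ f^n$ does not depend on $\zeta$, and neither does $\rho=\bar U(n,\ell)^*(F\circ f^n)\bar U(n,\ell)$. By~\eqref{eq-factor}, $\cK^nF=Z^*S^*\rho SZ$. The fixed layers include those that generate $\cF_0$, so by~\eqref{eq-pyth}, Lemma~\ref{lem-window} and~\eqref{eq-tele},
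\[
\|F\|_\bH^2-\|\cP^nF\|_\bH^2\ge\E\Var(S^*\rho S)\ge c\,\E\,\cE(\rho)\ge cn^{-2}\,\E\,\cE(F).
\]
The square roots of $\E\,\cE(F)$ and of~\eqref{eq-pyth} are seminorms bounded by $C\|F\|_\bH$. The general case follows by applying the above to $\E_{n-2\ell}F$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem-window}]
Let $G=S^*\rho S$, and let $\Delta_xG$ be $G$ minus its average over $\zeta_x$. Set
\[
D_1=\sum_x\E\|\Delta_xG\|_2^2,\qquad D_2=\sum_{x,x'}\E\|\Delta_x\Delta_{x'}G\|_2^2,
\]
where in this proof $\E$ is expectation over $\zeta$. The $\zeta_x$ are independent, so $G$ has an orthogonal Hoeffding decomposition $G=\sum_AG_A$ over finite sets $A\subset\Z^d$. We have $\Var G=\sum_{A\ne\emptyset}\E\|G_A\|_2^2$ and $D_i=\sum_A|A|^i\,\E\|G_A\|_2^2$. By Cauchy--Schwarz, $D_1^2\le D_2\Var G$. It therefore suffices to prove that $D_2\le C\cE(\rho)$ and $D_1\ge c\,\cE(\rho)$.

\emph{Step 1. Locality.}
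Let $\delta_x$ denote the difference produced by changing the word at $x$, and $\delta_A$ the difference produced by changing the words on a set $A\not\ni x$, possibly infinite. We claim that
\begin{equation}\label{eq-local}
|S|_*+|\delta_xS|_x\le C_\ell,\qquad
|\delta_x\delta_AS|_x+|(\delta_xS)(\delta_AS)^*|_x\le C_\ell\,e^{-\kappa\operatorname{dist}(x,A)/2}.
\end{equation}
Changing words changes the forcing at time $t$ by at most $C_\ell\theta_0^{|t-\ell|}$. By~\eqref{eq-LR}, conjugation by $\bar U(t,\ell)$ costs a factor $e^{2C_0\kappa|t-\ell|}$. The product is integrable, so $S$ and its restrictions to subintervals of time are bounded in $|\cdot|_*$. By Duhamel's formula, $\delta_xS$ is an integral of terms containing a factor $J_x$, which gives the first bound. Applying Duhamel's formula twice, the other two quantities are double integrals of terms of the form~\eqref{eq-sep} or their adjoints, with $B$ supported on $A$. This proves the claim.

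\emph{Step 2. The upper bound for $D_2$.}
Fix $x$. Differences of $G$ are unchanged if $\rho$ is replaced by $\rho'=\rho-r_\rho(x)I$. By~\eqref{eq-local}, $\|\delta_xG\|_2\le C_\ell d_x(\rho)$. For $x'\ne x$, the Leibniz rule expresses $\delta_x\delta_{x'}G$ as a sum of four terms. They have the form $(\delta_x\delta_{x'}S)^*\rho'S$ and $(\delta_xS)^*\rho'(\delta_{x'}S)$, or their mirror images. Hence
\[
\|\delta_x\delta_{x'}G\|_2\le C_\ell\bigl\{e^{-\kappa|x-x'|/2}d_x(\rho)+\|w_x^{-1}\rho'w_{x'}^{-1}\|_2+\|w_{x'}^{-1}\rho'w_x^{-1}\|_2\bigr\}.
\]
The squares sum over $x'$ to at most $C_\ell d_x(\rho)^2$. By Proposition~\ref{prop-E}(a), $D_2\le C_\ell\,\cE(\rho)$.

\emph{Step 3. Realizing the scatterers.}
For $|j|\le j_0$ and $\ell$ large, let $\zeta_x^j$ be the word obtained from $\bar\zeta_x$ by inserting the excursion $\eta$, shifted by $\ell+j$. Let $\zeta^{x,j}$ be $\bar\zeta$ with the word at $x$ replaced by $\zeta_x^j$. We claim that
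\begin{equation}\label{eq-real}
|S(\zeta^{x,j})-h_{x,j}|_x\to0\quad\text{as $\ell\to\infty$,}
\end{equation}
uniformly in $x$, $j$, $n$ and the fixed layers. Write $t=\ell+s$. For each fixed $s$, it follows from~\eqref{eq-holder} that $|\bar U(\ell+s,\ell)-e^{-isH}|_*\to0$ and that $(a_x^{\zeta^{x,j}}-a_x^{\bar\zeta})(\ell+s)\to g(s-j)$, uniformly in the other parameters. The two configurations differ only within a bounded distance of layer $\ell$. So the integrand defining $S(\zeta^{x,j})$ is bounded by $C\theta_1^{|s|}$ in both $|\cdot|_*$ and $|\cdot|_x$, with $C$ independent of $\ell$. The claim follows from Duhamel's formula and dominated convergence.

Let $\delta>0$, and fix $\ell$ so that the left-hand side of~\eqref{eq-real} is at most $\delta/2$. Suppose that $\zeta_z=\bar\zeta_z$ for $|z-x|\le R$, and let $\zeta'$ be $\zeta$ with the word at $x$ replaced by $\zeta_x^j$. Then $S(\zeta')S(\zeta)^*-I=(\delta_xS)(\zeta)\,S(\zeta)^*$. Compare this with its value $S(\zeta^{x,j})-I$ at $\zeta=\bar\zeta$, using~\eqref{eq-local} with $A=\{z:|z-x|>R\}$. For $R$ large enough, depending on $\ell$ and $\delta$, we obtain
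\begin{equation}\label{eq-close}
|S(\zeta')S(\zeta)^*-h_{x,j}|_x\le\delta .
\end{equation}

\emph{Step 4. The lower bound for $D_1$.}
We have $\E\|\Delta_xG\|_2^2=\frac12\E\|G(\zeta')-G(\zeta)\|_2^2$, where $\zeta'$ is now obtained by resampling $\zeta_x$. By Proposition~\ref{prop-gibbs}(c), the pair $(\zeta,\zeta')$ is as in Step~3, for any given $j$, with probability at least some $c_{\ell,R}>0$. On this event, by~\eqref{eq-close} and Proposition~\ref{prop-E}(a),
\[
\|G(\zeta')-G(\zeta)\|_2^2=\|[S(\zeta')S(\zeta)^*,\rho]\|_2^2\ge\tfrac12\|[h_{x,j},\rho]\|_2^2-\delta^2d_x(\rho)^2 .
\]
Sum over $x$ and $|j|\le j_0$. By Theorem~\ref{thm-poincare}, $D_1\ge\frac12c_{\ell,R}\,(c-C\delta^2)\,\cE(\rho)$, where $c$ and $C$ do not depend on $\delta$, $\ell$ or $R$. Choosing $\delta$ small at the outset completes the proof.
\end{proof}

\section{Spectral gap}\label{sec-gap}

In this section, we decompose $\cP$ into Fourier modes and describe its spectrum at small wave number.

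\subsection{Fourier decomposition}

Let $(\tau_zy)_x=y_{x+z}$. A random matrix $F$ is \emph{covariant} if $F_{x+z,x'+z}=F_{xx'}\circ\tau_z$. For example, $\Theta$, $V_n$ and the identity $I$ are covariant. Let $\cH$ be the Hilbert space of covariant matrices with
\[
\|F\|_0^2=\E\sum_x|F_{x0}|^2=\E\sum_x|F_{0x}|^2<\infty,
\]
where $|\cdot|$ is the Frobenius norm of an $m\times m$ block. Multiplication on either side by a covariant operator $V$ has norm at most $\sup_y\|V\|$ on $\cH$. Define $\cT(F)=m^{-1}\E\tr F_{00}$. This is a trace on bounded covariant operators, and $m\cT(F)$ is the inner product of $I$ and $F$.

Plancherel's theorem and translation invariance of the measure give, for $k\mapsto F_k$ in $L^2(\T^d,\cH)$,
\begin{equation}\label{eq-planch}
\Bigl\|\int e^{ik\cdot X}F_k\,dk\Bigr\|_\bH^2=(2\pi)^d\int\|F_k\|_0^2\,dk .
\end{equation}
Under this decomposition $\cK$, $\cP$ and $\E\,\cE$ act separately on each $F_k$, through
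\begin{gather*}
\cK_kF=(e^{-ik\cdot X}V_1^*e^{ik\cdot X})(F\circ f)V_1,\qquad \cP_kF=\E(\cK_kF|\cF_0),\\
\cE_k(F)=\|F-r_F\|_0^2+\sum_l\E|e^{ik_l}r_F(\mathbf e_l)-r_F(0)|^2 .
\end{gather*}
For real $k$, $\cK_k$ is an isometry of $\cH$. Let $\cH_\theta$ be the Banach space of $\cF_0$-measurable $F\in\cH$ with
\[
\|F\|_\theta^2=\|F\|_0^2+[F]_\theta^2<\infty,\qquad [F]_\theta=\sup_{r\ge1}\theta^{-r}\|F-\E_rF\|_0 .
\]

Let $F\in\cH_\theta$, and apply Theorem~\ref{thm-diss} and~\eqref{eq-tele} to $\int\phi(k)e^{ik\cdot X}F\,dk$. Every term is the integral of $|\phi(k)|^2$ against a continuous function of $k$. Letting $|\phi|^2$ concentrate at a point, we obtain for real $k$ and $n>2\ell$ that
\begin{align}
\cE_k(F)&\le Cn^2\bigl\{\|F\|_0^2-\|\cP_k^nF\|_0^2+\theta^{2n}[F]_\theta^2\bigr\},\label{eq-dissk}\\
\|\cK_k^nF-F\circ f^n\|_0^2&\le Cn^2\cE_k(F).\label{eq-telek}
\end{align}

\begin{prop}\label{prop-LY}
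The map $k\mapsto\cP_k$ is analytic on $\{k\in\C^d:|k|<\kappa\}$ with values in the bounded operators on $\cH_\theta$. For $F\in\cH_\theta$ and $n\ge1$,
\[
[\cP_0^nF]_\theta\le\theta^n[F]_\theta+C\|F\|_0,\qquad
\|\E(F\circ f^n|\cF_0)-\E F\|_0\le C\theta^{n/2}\|F\|_\theta .
\]
\end{prop}

\begin{proof}
Fix $r\ge1$. Let $y'$ be $y$ with the layers $j\le-r$ replaced, at each site, by a fixed admissible past depending only on the symbol in layer $1-r$. By Lemma~\ref{lem-cohom} and unitarity, $\|V_n(y)-V_n(y')\|\le C\sum_{j\ge0}\theta^{r+j}$. The matrix
\[
G=V_n(y')^*\bigl((\E_{r+n}F)\circ f^n\bigr)V_n(y')
\]
is $\cF_{(-r,n]}$-measurable, and $\|\cK_0^nF-G\|_0\le\theta^{r+n}[F]_\theta+C\theta^r\|F\|_0$. By Proposition~\ref{prop-gibbs}(b), applied to the zeroth column of $G$,
\[
\|\cP_0^nF-\E_rG\|_0\le\theta^{r+n}[F]_\theta+C\theta^r\|F\|_0 .
\]
Since $\E_r$ is an orthogonal projection, this gives the first inequality. The second follows from Proposition~\ref{prop-gibbs}(a), after replacing $F$ by $\E_{\lceil n/2\rceil}F$.

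Lemma~\ref{lem-cohom} holds in the norm $|\cdot|_*$. So the argument above with $n=1$ shows that $\cP_k$ is bounded on $\cH_\theta$ uniformly for complex $|k|<\kappa$. Since $k\mapsto\cP_kF$ is analytic in $\cH$, Cauchy's estimates give analyticity in operator norm on $\cH_\theta$.
\end{proof}

\subsection{The leading eigenvalue}

\begin{thm}\label{thm-gap}
There is $\gamma\in(0,1)$ such that for small $k$ the operator $\cP_k$ on $\cH_\theta$ has a simple eigenvalue $\lambda(k)$ with eigenvector $\chi_k$, and $\|\cP_k^n\|\le C\gamma^n$ on the complementary spectral subspace. Both $\lambda(k)$ and $\chi_k$ are analytic in $k$, with $\chi_0=I$ and
\[
\lambda(k)=1-k\cdot Dk+O(|k|^3),
\]
where $D$ is real, symmetric and positive definite.
\end{thm}

\begin{proof}
\emph{Step 1. The gap.}
We have $\cP_0I=I$ and $\cT\circ\cP_0=\cT$. Let $F\in\cH_\theta$ with $\cT(F)=0$. Then $\E r_F=0$, so $\|\E F\|_0^2\le\cE_0(F)$. By~\eqref{eq-telek} and Proposition~\ref{prop-LY},
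\begin{align*}
\|\cP_0^nF\|_0&\le\|\cK_0^nF-F\circ f^n\|_0+\|\E(F\circ f^n|\cF_0)-\E F\|_0+\|\E F\|_0\\
&\le Cn\,\cE_0(F)^{1/2}+C\theta^{n/2}\|F\|_\theta .
\end{align*}
Squaring and inserting~\eqref{eq-dissk} gives $\|\cP_0^nF\|_0^2\le Cn^4\{\|F\|_0^2-\|\cP_0^nF\|_0^2+\theta^n\|F\|_\theta^2\}$. Rearranging,
\[
\|\cP_0^nF\|_0^2\le(1-cn^{-4})\|F\|_0^2+\theta^n\|F\|_\theta^2 .
\]
Also $[\cP_0^nF]_\theta^2\le2\theta^{2n}[F]_\theta^2+C\|F\|_0^2$. For $n$ fixed and large, these inequalities show that $\cP_0^n$ is a strict contraction on $\ker\cT$ in the equivalent norm $(\|F\|_0^2+\theta^{n/2}[F]_\theta^2)^{1/2}$. Analytic perturbation theory~\cite[Chapter~VII]{Kato} now gives everything except the expansion of $\lambda$.

\emph{Step 2. The expansion.}
For real $k$, the antilinear isometry $F\mapsto e^{ik\cdot X}F^*e^{-ik\cdot X}$ intertwines $\cP_k$ and $\cP_{-k}$. Hence $\lambda(-k)=\overline{\lambda(k)}$, and the Hessian $-2D$ of $\lambda$ at $0$ is real.

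Next, $\partial_{k_l}\lambda(0)=-i\omega(V_1)$, where $\omega(V)=\cT([X_l,V^*]V)$. The trace property gives $\omega(VV')=\omega(V)+\omega(V')$ for covariant quasi-local unitaries. Since $\omega(\Theta\circ f)=\omega(\Theta)$, we have $\omega(V_1)=\omega(U(1,0))$. The diagonal blocks of $[X_l,H]$ vanish and $[X_l,J_x]=0$, so $\omega(U(t+\delta,t))=O(\delta^2)$. By additivity, $\omega(U(1,0))=0$. Thus $\nabla\lambda(0)=0$.

\emph{Step 3. Positivity.}
For small real $k$, Jensen's inequality gives
\[
\cE_k(\chi_k)\ge|\cT(\chi_k)|^2\sum_l|e^{ik_l}-1|^2\ge\tfrac12|k|^2 .
\]
Moreover $[\chi_k]_\theta=[\chi_k-I]_\theta\le C|k|$. Apply~\eqref{eq-dissk} to $\chi_k$, with $n$ so large that the term $Cn^2\theta^{2n}[\chi_k]_\theta^2$ is at most $\frac14|k|^2$. This yields $1-|\lambda(k)|^{2n}\ge c|k|^2$, so $D$ is positive definite.
\end{proof}

\section{Applications of Theorem~\ref{thm-gap}}\label{sec-proofs}

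In this section, we prove Theorems~\ref{thm-heat} and~\ref{thm-spde}. Write $\varphi^N$ for multiplication by $\varphi(x/N)$. If $\varphi$ is a Schwartz function and $W$ is quasi-local, then by Proposition~\ref{prop-E}(b),
\begin{equation}\label{eq-comm}
\|\varphi^N\|_2=O(N^{d/2}),\qquad\|[W,\varphi^N]\|_2\le C|W|_*N^{d/2-1}.
\end{equation}
Similarly $\|[W,e^{ik\cdot X}]\|\le C|W|_*|k|$, by the bound on the matrix entries of $W$.

To pass from $V_n$ back to the true propagator, let $0\le s<1$, fix $r\ge1$, and let $n=[t]-r\ge1$. By Lemma~\ref{lem-cohom},
\begin{equation}\label{eq-back}
U^y(t,s)=W'\,(V_n\circ f^r)\,W+O(\theta^r)
\end{equation}
in operator norm, where
\[
W'=U^y(t,[t])\,\Theta(f^{[t]}y)^{-1},\qquad W=V_r(y)\,\Theta(y^{[r]})\,U^{y^{[r]}}(0,s).
\]
These operators are unitary, $|W'|_*\le C$, $|W|_*\le C_r$, and $W$ is $\cF_r$-measurable.

\subsection{The mean energy}

\begin{proof}[Proof of Theorem~\ref{thm-heat}(a)]
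For $F\in\cH$, let $\|F\|_1=\sum_z\E|F_{z0}|$. We first show that for small real $k\ne0$,
\begin{equation}\label{eq-l1}
\sup_n\|\cP_k^nI-\lambda(k)^nI\|_1\le C|k|^{1/2}.
\end{equation}
Let $F_j=\cP_k^j(\cP_k-\lambda(k))I$. The vector $F_0=(\cP_k-\lambda(k))(I-\chi_k)$ lies in the complementary spectral subspace and has norm $O(|k|)$. Hence $\|F_j\|_0\le C|k|\gamma^j$. On the other hand, $|(F_j)_{z0}|\le Ce^{Cj-\kappa|z|}$ because $V_1$ is quasi-local. Use the first bound and Cauchy--Schwarz for $|z|\le C'(j+\log|k|^{-1})$, with $C'$ large, and the second bound for the other $z$. This gives $\|F_j\|_1\le C|k|^{1/2}\gamma^{j/2}$. Since $|\lambda(k)|\le1$ and $\cP_k^nI-\lambda(k)^nI=\sum_{j<n}\lambda(k)^{n-1-j}F_j$, we obtain~\eqref{eq-l1}.

Now let $k=\xi/N$ with $\xi$ in a compact set, and write $U=U^y(N^2t,0)$. Using~\eqref{eq-back} and conditioning on $\cF_r$,
\[
\E\,U^*e^{ik\cdot X}U=\E\,W^*e^{ik\cdot X}\bigl((\cP_k^nI)\circ f^r\bigr)W+O(\theta^r+|k|).
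\]
By the Schur test, $\|\E\,W^*e^{ik\cdot X}(F\circ f^r)W\|\le C_r\|F\|_1$ for $F\in\cH$. By~\eqref{eq-l1}, the right-hand side above therefore equals $\lambda(k)^ne^{ik\cdot X}+O(\theta^r+C_r|k|^{1/2})$. Also $\lambda(k)^n\to e^{-t\xi\cdot D\xi}$ uniformly in $\xi$. Let $N\to\infty$ and then $r\to\infty$. Integrating in $\xi$, we obtain $\|\E\,U^*\varphi^NU-\varphi_t^N\|\to0$ whenever
\begin{equation}\label{eq-band}
\varphi(z)=\int\hat\varphi(\xi)e^{i\xi\cdot z}\,d\xi,\qquad\hat\varphi\in C_c^\infty(\R^d).
\end{equation}
Every $\varphi\in C_c(\R^d)$ is a uniform limit of such functions, and the result follows.
\end{proof}

\subsection{Self-averaging}

The remaining statements rest on the following result. Its proof uses a martingale decomposition in the style of Gordin~\cite{Gordin}.

\begin{prop}\label{prop-self}
Let $\Gamma_N$ be deterministic operators with $\|\Gamma_N\|\le C$ and $\|\Gamma_N\|_2^2\le CN^d$. Let $0\le s_N\le t_N$ with $(t_N-s_N)/N^2\to t>0$, and write $U=U^y(t_N,s_N)$. Then for $\varphi\in C_c(\R^d)$,
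\[
N^{-d}\tr\bigl(\Gamma_N(U^*\varphi^NU-\varphi_t^N)\bigr)\to0\quad\text{in $L^2(\Omega)$.}
\]
\end{prop}

\begin{proof}
We have $N^{-d}\|\varphi^N\|_2^2\to m\|\varphi\|_{L^2}^2$ for continuous, rapidly decaying $\varphi$. By Cauchy--Schwarz and approximation in $L^2(\R^d)$, we may thus assume~\eqref{eq-band}. By invariance of the measure we may assume $s_N<1$. By~\eqref{eq-comm} and~\eqref{eq-back}, the quantity in question equals
\[
N^{-d}\tr\bigl(W\Gamma_NW^*((\cK^n\varphi^N)\circ f^r-\varphi_t^N)\bigr)+O(\theta^r+C_rN^{-1}).
\]
As $W$ is $\cF_r$-measurable, it suffices to prove that $N^{-d}\tr(\Gamma(\cK^n\varphi^N-\varphi_t^N))\to0$ in $L^2$. Here $n/N^2\to t$, and $\Gamma$ is $\cF_0$-measurable and satisfies the bounds for $\Gamma_N$ almost surely.

With $k=\xi/N$, define
\[
\Phi_j=\int\hat\varphi(\xi)\,\lambda(k)^{n-j}e^{ik\cdot X}\chi_k\,d\xi,\qquad0\le j\le n .
\]
By~\eqref{eq-planch}, both $\|\Phi_n-\varphi^N\|_\bH$ and $\|\Phi_0-\varphi_t^N\|_\bH$ are $o(N^{d/2})$. So it is enough to estimate
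\[
\tr\bigl(\Gamma(\cK^n\Phi_n-\Phi_0)\bigr)=\sum_{j<n}\tr\bigl(V_j\Gamma V_j^*\,(M_j\circ f^j)\bigr),\qquad M_j=\cK\Phi_{j+1}-\Phi_j .
\]
Call a random matrix a \emph{martingale difference} if it is $\cF_1$-measurable and has zero conditional expectation given $\cF_0$. Each $M_j$ is one, since $\cP\Phi_{j+1}=\Phi_j$. As $V_j\Gamma V_j^*$ is $\cF_j$-measurable, the $n$ summands are orthogonal.

By analyticity, $\cK_k\chi_k-\lambda(k)\chi_k=\sum_lk_lB_l+O(|k|^2)$ in $\cH$, where the $B_l$ are martingale differences. Fix $\delta>0$. Define covariant matrices $B_l'$ by setting $(B'_l)_{0z}=0$ for $|z|>R$, and letting $(B'_l)_{0z}$ for $|z|\le R$ be the conditional expectation of $(B_l)_{0z}$ given $(y_x)_{|x|\le R}$. The sites are independent, so $B_l'$ is again a martingale difference. Choose $R$ so that $\|B_l-B'_l\|_0\le\delta$. By~\eqref{eq-planch},
\[
M_j=N^{-1}\sum_l\phi_{j,l}B'_l+M'_j,\qquad
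\sum_x|\phi_{j,l}(x)|^2\le CN^d,\qquad\|M'_j\|_\bH\le C(\delta+N^{-1})N^{d/2-1},
\]
where the $\phi_{j,l}$ are deterministic functions on $\Z^d$.

Let $\Gamma'=(V_j\Gamma V_j^*)\circ f^{-j}$. It is $\cF_0$-measurable and has the same norms as $\Gamma$. By Cauchy--Schwarz, $\E|\tr(\Gamma'M'_j)|^2\le C(\delta+N^{-1})^2N^{2d-2}$. Next,
\[
\tr(\Gamma'\phi_{j,l}B'_l)=\sum_x\phi_{j,l}(x)\sum_{|z-x|\le R}\tr\bigl((B'_l)_{xz}\Gamma'_{zx}\bigr).
\]
Given $\cF_0$, the terms in the outer sum have mean zero, and those with $|x-x'|>2R$ are independent. Since $\|\Gamma'\|\le C$, this expression has second moment at most $C_RN^d$. Summing over $j<n=O(N^2)$,
\[
N^{-2d}\,\E\bigl|\tr\bigl(\Gamma(\cK^n\Phi_n-\Phi_0)\bigr)\bigr|^2\le C_RN^{-d}+C(\delta+N^{-1})^2 .
\]
Let $N\to\infty$ and then $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-heat}(b)]
The initial state grows at most polynomially almost surely, so the solution is well defined by~\eqref{eq-LR}. We may suppose that $\varphi\ge0$. Let $U=U^y(N^2t,0)$ and $G=U^*\varphi^NU$, and let $\Gamma$ be the covariance operator of $\psi(0)$. The quantity of interest is $N^{-d}\langle\psi(0),G\psi(0)\rangle$. Given $y$, it has mean $N^{-d}\tr(\Gamma G)$. Under either assumption on $\psi(0)$, its conditional variance is at most $CN^{-2d}\|G\|_2^2=O(N^{-d})$.

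Let $\pi$ be the projection onto the sites $|x|\le RN$. By Proposition~\ref{prop-self},
\[
N^{-d}\tr(\pi\Gamma\pi G)\to\int_{|z|\le R}u\,\varphi_t\,dz,\qquad N^{-d}\tr(\pi G)\to m\int_{|z|\le R}\varphi_t\,dz .
\]
Since $\tr G=\tr\varphi^N$, it follows that $N^{-d}\tr((I-\pi)G)\to m\int_{|z|>R}\varphi_t\,dz$. As $G\ge0$, Cauchy--Schwarz gives
\[
|\tr(\Gamma G)-\tr(\pi\Gamma\pi G)|\le2\|\Gamma\|\,(\tr G)^{1/2}\bigl(\tr((I-\pi)G)\bigr)^{1/2}.
\]
Letting $N\to\infty$ and then $R\to\infty$, we find that $N^{-d}\tr(\Gamma G)\to\int u\,\varphi_t=\int\varphi\,u_t$ in probability.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-spde}]
Take times $t_1,\dots,t_q$ and real functions $\varphi^1,\dots,\varphi^q\in C_c(\R^d)$. Let $U_i=U^y(N^2t_i,0)$. Then $\sum_iY^N_{t_i}(\varphi^i)=\langle\psi(0),G\psi(0)\rangle-\tr G$, where
\[
G=N^{-d/2}\sum_iU_i^*(\varphi^i)^NU_i .
\]
This operator is self-adjoint of finite rank, with $\|G\|=O(N^{-d/2})$ and $\|G\|_2=O(1)$. Diagonalizing $G$, we see that the conditional expectation of $\exp(i\sum_jY^N_{t_j}(\varphi^j))$ given $y$ is
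\[
e^{-i\tr G}\det(I-iG)^{-1}=\exp\bigl(-\tfrac12\|G\|_2^2+O(N^{-d/2})\bigr).
\]
Expand $\|G\|_2^2=\tr G^2$. For $t_i>t_j$, apply Proposition~\ref{prop-self} to $U_iU_j^*=U^y(N^2t_i,N^2t_j)$ with $\Gamma_N=(\varphi^j)^N$. Terms with $t_i=t_j$ are Riemann sums. We obtain
\[
\|G\|_2^2\to m\sum_{i,j}\int\varphi^i_{|t_i-t_j|}\,\varphi^j\,dz\quad\text{in probability.}
\]
The result follows by bounded convergence.
\end{proof}

\begin{rmk}\label{rmk-energy}
The usual local energy for~\eqref{eq-chain} is
\[
\mathsf e_x=\tfrac12|\dot q_x|^2+\tfrac12\nu^2|q_x|^2+\tfrac14\sum_{|x'-x|=1}|q_x-q_{x'}|^2.
\]
For $\varphi\in C_c^\infty(\R^d)$, summation by parts gives
\[
\sum_x\varphi(x/N)(2\mathsf e_x-|\psi_x|^2)=\operatorname{Re}\bigl\langle Qq,\bigl(Q^{-1}[\varphi^N,Q]+\tfrac12Q^{-1}(\Delta\varphi^N)Q^{-1}\bigr)Qq\bigr\rangle,
\]
where $\Delta\varphi^N$ is multiplication by the lattice Laplacian of $\varphi(\cdot/N)$. The kernels of $Q^{\pm1}$ decay exponentially. So the operator on the right has operator norm $O(N^{-1})$, trace norm $O(N^{d-1})$ and Hilbert--Schmidt norm $O(N^{d/2-1})$. These three bounds show that, for such $\varphi$, Theorems~\ref{thm-heat}(a), \ref{thm-heat}(b) and~\ref{thm-spde} respectively hold with $2\mathsf e_x$ in place of $|\psi_x|^2$ at positive times, the fluctuation field being centered by its mean.
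\end{rmk}

\section{Comparison with the stochastic equation}\label{sec-sde}

In this section, we prove Theorem~\ref{thm-sde}. We restore the dependence on $\eps$, and $H$ and $v$ have their original meaning.

Write $\mathcal J_xF=[F,J_x]$. For the SDE~\eqref{eq-sde}, the means of quadratic observables evolve with generator
\[
\cL F=i[H,F]+\tfrac12\Sigma\sum_x\mathcal J_x^2F .
\]
The deterministic elements of $\cH$ are convolution operators with symbols $F(p)$ in $L^2(\T^d,\C^{m\times m})$. On this space, define $\cL_kF=e^{-ik\cdot X}\cL(e^{ik\cdot X}F)$.

\begin{prop}\label{prop-L}
Zero is an isolated simple eigenvalue of $\cL_0$.
\end{prop}

\begin{proof}
Let $A(p)=-iH(p)-\frac12\Sigma\,ee^*$. Then
\[
(\cL_0F)(p)=A(p)^*F(p)+F(p)A(p)+\Sigma\,ee^*\int_{\T^d}e^*F(p')e\,\frac{dp'}{(2\pi)^d}.
\]
Cyclicity of $e$ is unaffected by adding a multiple of $ee^*$, so $e$ is cyclic for $H(p)$. An eigenvector of $A(p)$ with imaginary eigenvalue would be an eigenvector of $H(p)$ orthogonal to $e$. Hence the spectrum of $A(p)$ lies in the open left half-plane, uniformly in $p$, and the map $F\mapsto A^*F+FA$ is invertible. Since $\cL_0$ is a rank one perturbation of this map, its spectrum near $0$ is discrete and its kernel is at most one-dimensional. Finally, $\cL_0I=0$, $\cT\circ\cL_0=0$ and $\cT(I)=1$, so there is no Jordan block.
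\end{proof}

Consequently, $\cL_k$ has an analytic eigenvalue $\varrho(k)$ with $\varrho(0)=0$. The diffusion matrix of~\eqref{eq-sde} is $D_0=-\frac12\nabla^2\varrho(0)$. For the Schr\"odinger equation, solving the rank one eigenvalue problem gives $D_0=2\Sigma^{-1}I$.

\begin{proof}[Proof of Theorem~\ref{thm-sde}]
With time measured in units of $\eps^2$, the generator of the propagator is $-i\eps^2H+\eps\sum_xv^{y_x}(t)J_x$. For small complex $\eps$, the bound~\eqref{eq-LR} is replaced by $e^{C|\eps||t-s|}$. The proof of Lemma~\ref{lem-cohom} then shows that $V_1^{\pm1}$ are analytic in $\eps$, with H\"older bounds that hold uniformly for some fixed $\theta<1$. This $\theta$ can be used in Section~\ref{sec-gap} for every small real $\eps$. Writing $V_1^{-1}$ in place of $V_1^*$, we see as in Proposition~\ref{prop-LY} that $\cP_k$ is jointly analytic in $(k,\eps)$ near $(0,0)$.

The $J_x$ commute with each other, so $H$ enters $\Theta$ only at order $\eps^3$. Hence
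\[
V_1=\exp\Bigl(\eps\sum_x\hat v(y_x)J_x\Bigr)-i\eps^2H+O(\eps^3),\qquad\hat v=\tilde v+\vartheta\circ f-\vartheta,
\]
where $\vartheta(y)=\int_{-\infty}^0(v^{y^{[0]}}-v^y)\,dt$ is H\"older on $\Lambda$. The observable $\hat v$ has mean zero and the same asymptotic variance as $\tilde v$, so
\begin{equation}\label{eq-GK}
\tfrac12\int\hat v^2\,d\mu+\sum_{j\ge1}\int\hat v\;\hat v\circ f^j\,d\mu=\tfrac12\Sigma .
\end{equation}

Expand $\cP_k=P_0+\eps P_1+\eps^2P_2+O(\eps^3)$. Here $P_0F=\E(F\circ f|\cF_0)$. By the estimates in Proposition~\ref{prop-LY} with $V_1=I$, the eigenvalue $1$ of $P_0$ is isolated and its spectral projection is $\E$. Since $\hat v$ has mean zero, $\E P_1\E=0$. By the reduction process of~\cite[Sections~II.2.3, VII.1.3]{Kato}, the part of $\cP_k$ with spectrum near $1$ is similar, analytically in $(k,\eps)$, to the operator
\[
1+\eps^2\,\E\Bigl(P_2+\sum_{j\ge0}P_1P_0^j(1-\E)P_1\Bigr)\E+O(\eps^3)
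\]
on the range of $\E$. The coefficient of $\eps^2$ consists of the commutator with $iH$ in the fibre $k$, and terms $\mathcal J_x\mathcal J_{x'}$ multiplied by correlations of $\hat v(y_x)$ and $\hat v(f^jy_{x'})$. These correlations vanish for $x\ne x'$. By~\eqref{eq-GK}, the coefficient is $\cL_k$.

It follows from Proposition~\ref{prop-L} that $\cP_k$ has an eigenvalue $1+\eps^2\varrho_\eps(k)$, where $\varrho_\eps(k)$ is jointly analytic and $\varrho_0=\varrho$. At $k=0$ the eigenvalue $1$ persists, so $\varrho_\eps(0)=0$ and this branch is $\lambda(k)$. One step has duration $\eps^2$, so $D_\eps=-\frac12\nabla^2\varrho_\eps(0)=D_0+O(\eps)$.
\end{proof}

\end{document}
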